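\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{Flatness Estimates and De Giorgi's Theorem for Sets of Finite Perimeter in Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
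\maketitle

\begin{abstract}
We prove that, in every Carnot group, a set of locally finite perimeter blows up to a unique vertical half-space at almost every boundary point, and that its perimeter measure is carried by countably many $C^1_H$ hypersurfaces. This extends De Giorgi's structure theorem to arbitrary step. It follows from a Carleson-type bound on the balls in which the set is not flat. Each such ball is charged to a difference of norms of the horizontal derivative at two scales.
\end{abstract}

\section{Introduction}

This paper concerns the structure of sets of finite perimeter in Carnot groups. In Euclidean space, De Giorgi \cite{DG} proved that such a set blows up to a half-space at almost every boundary point, and deduced that its boundary is rectifiable. Franchi, Serapioni and Serra Cassano extended this to Heisenberg groups \cite{FSSC1} and to groups of step 2 \cite{FSSC2}. They showed that blow-ups have constant horizontal normal, and that in step 2 a set with constant normal is a vertical half-space.

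The last statement can fail in step 3, and whether De Giorgi's theorem holds in general has been a basic open problem of the theory. Ambrosio, Kleiner and Le Donne \cite{AKL} proved that, at almost every point, \emph{some} sequence of scales produces a vertical half-space. This gives neither uniqueness of the blow-up nor rectifiability. To our knowledge both were open even in the Engel group.

We prove both in every Carnot group. The method comes from the work of Huysmans and Said \cite{HS} on transport by $BV$ vector fields. They measure the oscillation of the direction $Du/|Du|$ between two scales by a difference of norms, use it to control an anisotropic average adapted to that direction, and exploit the fact that such differences telescope. We show that these differences also pay for every ball in which a set fails to be flat.

To state the results, let $\G$ be a Carnot group, identified with its Lie algebra $V_1\oplus\dots\oplus V_s$, where $V_1=\R^m$ and $m\ge2$. We write $\delta_r$ for the dilations, $d$ for the Carnot--Carath\'eodory distance, $B(x,r)$ for its open balls, and $B_r=B(0,r)$. Haar measure is normalised by $|B_r|=r^Q$. For $w\in V_1$ let $X_w$ be the corresponding left-invariant vector field, and let $Du$ be the horizontal gradient, so that $X_wu=w\cdot Du$.

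A set $E$ has locally finite perimeter if $D1_E=\nu_E|D1_E|$ is a Radon measure. It has \emph{constant normal} $e$ if $X_e1_E\ge0$ and $X_w1_E=0$ for $w\perp e$. For a unit vector $e\in V_1$, the \emph{height} $h_e(x)$ is the inner product of $e$ with the $V_1$-component of $x$. It is a $1$-Lipschitz homomorphism, and the sets $\{h_e>c\}$ are the \emph{vertical half-spaces}. We measure flatness by
\[
\beta_E(x,r)=\inf_{e,c}\ r^{-Q}\big|(E\triangle\{h_e>c\})\cap B(x,r)\big|.
\]

Our main estimate bounds the total size of the non-flat balls over all scales.

\begin{mainthm}\label{thmA}
For all $\eta,M>0$ there is $C=C(\G,\eta,M)$ such that every set $E\subset\G$ of locally finite perimeter satisfies
\[
\int_0^1\Big|\Big\{x\in B_1:\ \beta_E(x,r)>\eta,\ \ |D1_E|(B(x,r))\le Mr^{Q-1}\Big\}\Big|\,\frac{dr}{r^2}\le C\big(1+|D1_E|(B_4)\big).
\]
\end{mainthm}

De Giorgi's theorem follows. By a $C^1_H$ hypersurface we mean a set $\{f=0,\ Df\neq0\}$, where $f$ and $Df$ are continuous.

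\begin{maincor}[De Giorgi's theorem in Carnot groups]\label{corB}
Let $E$ have locally finite perimeter in any Carnot group. For $|D1_E|$-almost every $x$,
\[
\delta_{1/r}(x^{-1}E)\longrightarrow\{h_{\nu_E(x)}>0\}\qquad\text{in }L^1_{\rm loc}\text{ as }r\to0.
\]
Moreover, $|D1_E|$ is concentrated on countably many $C^1_H$ hypersurfaces.
\end{maincor}

Beyond step 2, Corollary \ref{corB} was known in groups where all constant-normal sets are half-spaces; see Marchi \cite{Ma} and Le Donne and Moisala \cite{LM}. For constant-normal sets themselves, Bellettini and Le Donne \cite{BL} proved rectifiability in step at most 4. Don, Le Donne, Moisala and Vittone \cite{DLMV} covered the boundary, in any group, by sets with a weaker cone property. In the first Heisenberg group, quantitative flatness estimates appear in \cite{CKN,CFO,NY}. Those of \cite{CKN,NY} have explicit rates, whereas our constant comes from compactness.

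Other work on the fine structure of $BV$ functions in Carnot groups includes the recent paper \cite{DGMV} on the rank-one theorem. We also mention that intrinsic Lipschitz graphs of higher codimension can be nowhere differentiable \cite{JNV}.

Besides \cite{HS}, we borrow several ideas. From \cite{AKL} we take the observation that conjugating a monotone direction by an invariant one gives a monotone direction, and the resulting induction on the invariant directions. The open semigroup behind Lemma \ref{lem:step} appears in \cite{BL}. Naor and Young \cite{NY} use stretching automorphisms to study long thin regions in the Heisenberg group. We iterate covering estimates as in quantitative stratification \cite{CN}. Martingale versions of the differences of norms are used in \cite{ASW}.

\subsection{Motivation}

Consider the Engel group, with coordinates $(x_1,t,x_3,x_4)$ and horizontal fields
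\[
X_1=\partial_1+t\,\partial_3+\tfrac{t^2}{2}\,\partial_4,\qquad X_2=\partial_t .
\]
The cone $\{x_4>0\}$ has constant normal but is not a vertical half-space; compare \cite{FSSC2,AKL}. The set $\{x_1>0\}\cup\{x_1>-1,\ x_4>0\}$ also has constant normal. It blows down to a half-space, yet it blows up to the cone at $(-\frac12,0,0,0)$. So flatness does not pass from large scales to small ones, and one has to count the places where it is lost.

The example also suggests the count. The perimeter of the cone has density $t^2/2$, so the part with $|t|\le\lambda$ has mass of order $\lambda^3$. In any group, the density along an invariant direction is a nonnegative polynomial, and the exponent $3$ persists in the following form, proved in the appendix.

\begin{proposition}\label{prop:poly}
If $p$ is a polynomial of degree at most $s$ that is nonnegative on $\R$, then for all $\sigma>0$,
\[
\int_0^1(\sigma|p'|-p)_+\,dt\le C(s)\,\sigma^3\int_0^1p\,dt .
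\]
\end{proposition}

A general set does not have constant normal, but a difference of norms controls the \emph{square} of the angle by which its normal turns. The proof rests on the inequality $3>2$. In Subsection \ref{sec:stretch} we follow a non-flat ball through longer and longer boxes. In Subsection \ref{sec:count} we show that few non-flat balls can lead to the same box. In Subsection \ref{sec:norms} we charge the last box to a difference of norms. The proofs are in Section \ref{sec:main}.

\section{Outline of the proof}

Until Subsection \ref{sec:final} we assume that $\G$ is a \emph{free} Carnot group. Then each $A\in GL(V_1)$ extends to an automorphism $\Phi_A$. Put
\[
d_A(x,y)=d(\Phi_A^{-1}x,\Phi_A^{-1}y),\qquad B_A(x,r)=x\,\Phi_A(B_r),\qquad v_{x,A}(y)=v(x\,\Phi_Ay).
\]
Since $d_A$ is the Carnot--Carath\'eodory distance of the norm $|A^{-1}w|$, we have
\begin{equation}\label{eq:basic}
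X_w(v_{x,A})=(X_{Aw}v)_{x,A},\qquad B_A(x,r)\subset B_{A'}\big(x,\|A'^{-1}A\|\,r\big).
\end{equation}
Let $N_A(Z)$ be the largest cardinality of a subset of $Z$ whose points are at mutual $d_A$-distance at least $1$. We call a subset of this cardinality a \emph{net}. The balls $B_A(x,1)$ centred on a net cover $Z$.

For a unit vector $e\in V_1$, the \emph{stretch} $S_\lambda=S^e_\lambda\in GL(V_1)$ fixes $e$ and multiplies $e^\perp$ by $\lambda$. The map $\Phi_{S_\lambda}$ preserves $h_e$ and is $1$-Lipschitz for $\lambda\le1$. Its Jacobian is $\lambda^\Gamma$ for an integer $\Gamma\ge1$. Orthogonal matrices induce isometries, so no constant below depends on $e$. We fix $\theta=1/100$.

Let $\cL$ be the set of measurable $v:\G\to[0,1]$ with the weak-$*$ topology, a compact metrisable space. Let $\cT_R$ be the set of $\zeta\in C_c^\infty(B_R)$ with $0\le\zeta\le1$ and $|D\zeta|\le1$. The failure of $v\in\cL$ to have constant normal $e$ is measured by
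\[
\cE^e_R(v)=\sup\Big\{\int v\,X_w\zeta\ :\ \zeta\in\cT_R,\ |w|\le1,\ w\cdot e\ge0\Big\}.
\]
Note that $|\int vX_w\zeta|\le\cE_R^e(v)$ when $w\perp e$ and $|w|\le1$.

\subsection{Stretching an overhang}\label{sec:stretch}

Fix a smooth probability density $\phi$ supported in $B_1$ and invariant under $\Phi_A$ for orthogonal $A$. Set
\[
\phi_\rho=\rho^{-Q}\phi\circ\delta_{1/\rho},\qquad \langle v\rangle_{p,\rho}=\int v(py)\,\phi_\rho(y)\,dy .
\]
Let $C_0\ge1$ and $R_0\ge2$ be the constants of Lemma \ref{lem:step} below, which depend only on $\G$. Fix $\gamma\in(0,\frac14)$ and put $\kappa=\gamma/(10C_0)$.

We say that $v\in\cL$ has an \emph{overhang} in direction $e$ if there are points $p,q$ with
\begin{equation}\label{eq:overhang}
p,q\in\overline{B}_{1-\gamma},\qquad h_e(q)-h_e(p)\ge\gamma,\qquad \langle v\rangle_{p,\kappa}-\langle v\rangle_{q,\kappa}\ge\gamma .
\end{equation}
The overhang is \emph{strong} if \eqref{eq:overhang} holds with $2\gamma$ in place of $\gamma$ and the same $\kappa$. Both conditions are closed in $\cL$ and depend only on $v|_{B_1}$. A nondecreasing function of $h_e$ has no overhang in direction $e$.

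An overhang occupies a vanishing fraction of a box that is stretched along $e^\perp$. Nevertheless it remains visible for as long as the normal stays almost constant.

\begin{proposition}\label{prop:persist}
There is $\epsilon_0=\epsilon_0(\G,\gamma)>0$ with the following property. Let $v\in\cL$ have a strong overhang in direction $e$, and put $v_j=v_{0,S_{\theta^{-j}}}$. If
\[
\cE^e_{R_0}(v_j)\le\epsilon_0\,\theta^{j/8}\qquad\text{for }1\le j\le J,
\]
then each of $v_0,\dots,v_J$ has an overhang in direction $e$.
\end{proposition}

\subsection{Counting overhangs}\label{sec:count}

Fix $e$. For $v\in\cL$, let $\Sigma_j(v)$ be the set of $x\in\overline B_1$ such that $v_{x,S_{\theta^i}}$ has an overhang in direction $e$ for every $i=0,\dots,j$. Put
\[
\cN_j(v)=N_{S_{\theta^j}}(\Sigma_j(v)).
\]
Comparing volumes gives $\cN_j(v)\le C\theta^{-j\Gamma}$. For functions with almost constant normal we gain a power larger than $2$.

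\begin{proposition}\label{prop:count}
There are an integer $n\ge1$ and a radius $R\ge R_0$, depending only on $\G$ and $\gamma$, such that every $v\in\cL$ with $\cE^e_R(v)\le1/R$ satisfies
\[
\cN_n(v)\le\theta^{n(5/2-\Gamma)} .
\]
\end{proposition}

\subsection{Differences of norms}\label{sec:norms}

Let $F=Du$ be a finite measure and let $\cD_k$, $k\in\mathbb Z$, be nested partitions of $\G$ into cubes of size $\theta^k$. The norms
\[
M_k=\sum_{I\in\cD_k}|F(I)|
\]
play the role of $\|\nabla u*\varphi_\epsilon\|_{L^1}$ in \cite{HS}. They increase with $k$ and are bounded by $|F|(\G)$, so the differences $M_k-M_{k-j}$ sum over $k$ to at most $j|F|(\G)$.

Start from a ball of radius $a$ with a strong overhang, and stretch it to a box of height $a$ and length $a/\lambda$. By Proposition \ref{prop:persist}, the overhang survives until the normal turns by an angle of about $\lambda$. At that point the box contributes about $\lambda^2\cdot(\text{volume})/a$ to a difference of norms. By Proposition \ref{prop:count}, the balls that lead to this box fill a fraction $O(\lambda^{5/2})$ of it. Summing over $\lambda$ and $a$ gives the key estimate.

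\begin{proposition}\label{prop:key}
Let $u\in\cL$ have compact support, with $Du$ a finite measure. Let $Z_r$ be the set of $x$ such that $y\mapsto u(x\,\delta_ry)$ has a strong overhang in every direction. Then
\[
\int_0^\infty|Z_r|\,\frac{dr}{r^2}\le C(\G,\gamma)\,|Du|(\G).
\]
\end{proposition}

\begin{remark}
In \cite{HS} the pigeonhole principle selects one band of scales with a small difference of norms. A single band would not be enough here, since Corollary \ref{corB} concerns all small scales. The gap between the exponents $3$ and $2$ is what allows us to sum over all bands and all aspect ratios.
\end{remark}

\section{Main results}\label{sec:main}

In the first three subsections, $\lesssim$ denotes an inequality up to a constant depending only on $\G$, $\phi$, $\gamma$, and on other parameters where indicated. The norm $\|\cdot\|_{C^1}$ is taken in exponential coordinates.

\subsection{Proof of Proposition \ref{prop:persist}}

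\begin{lemma}\label{lem:step}
There are $C_0\ge1$ and $R_0\ge2$, depending only on $\G$, such that the following holds. Let $v\in\cL$, let $0<\rho\le1/C_0$, and let $\zeta$ be a smooth probability density supported in $B_1$. Then some point $p$ within distance $C_0\rho$ of $\supp\zeta$ satisfies
\[
\langle v\rangle_{p,\rho}\ge\int v\zeta-C(\G)\,\|\zeta\|_{C^1}\,\cE^e_{R_0}(v).
\]
\end{lemma}

\begin{proof}
Complete $e$ to an orthonormal basis of $V_1$. Every element of $\G$ is a finite product of exponentials of multiples of basis vectors. By Sard's theorem, there is therefore a sequence of basis vectors $w_1,\dots,w_N$ for which
\[
\Psi(t)=\exp(t_1w_1)\cdots\exp(t_Nw_N)
\]
has a regular point. As $\Psi$ is polynomial, it has one in $(0,1)^N$. Hence $\Psi((0,1)^N)$ contains a ball $B(g_0,\rho_0)$ with $\rho_0\le1$. Set $C_0=N/\rho_0$, $R_0=N+1$ and $g_1=\delta_{\rho/\rho_0}g_0$. Then $d(0,g_1)\le C_0\rho$ and $B(g_1,\rho)\subset\Psi((0,1)^N)$.

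Each $g\in B(g_1,\rho)$ is thus the endpoint of a path $g(\tau)$ from $0$, of length at most $N$, made of segments in the directions $w_i$. All these directions satisfy $w_i\cdot e\ge0$. Put $\zeta_\tau(y)=\zeta(y\,g(\tau)^{-1})$. Then $\zeta_\tau/(C\|\zeta\|_{C^1})\in\cT_{R_0}$, and on the $i$-th segment
\[
\frac{d}{d\tau}\int v(y\,g(\tau))\,\zeta(y)\,dy=-\int v\,X_{w_i}\zeta_\tau\ge-C\|\zeta\|_{C^1}\cE^e_{R_0}(v).
\]
Integrate in $\tau$, and average over $g=g_1z$ against $\phi_\rho(z)$. This gives
\[
\int\langle v\rangle_{yg_1,\rho}\,\zeta(y)\,dy\ge\int v\zeta-CN\|\zeta\|_{C^1}\cE^e_{R_0}(v).
\]
So we may take $p=yg_1$ for a suitable $y\in\supp\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:persist}]
Let $p,q$ form the strong overhang of $v_0$. Write $\Phi=\Phi_{S_\theta}$, so that $v_j=v_{j+1}\circ\Phi$. Put $\kappa_j=\kappa(j+1)^{-2}$ and $p_0=p$.

Given $p_j$ with $j<J$, let $\zeta_j$ be the push-forward under $\Phi$ of the density $\phi_{\kappa_j}(p_j^{-1}\,\cdot)$. Then
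\[
\int v_{j+1}\zeta_j=\langle v_j\rangle_{p_j,\kappa_j},\qquad \supp\zeta_j\subset B(\Phi p_j,\kappa_j),\qquad \|\zeta_j\|_{C^1}\lesssim(j+1)^{2(Q+s)} .
\]
Apply Lemma \ref{lem:step} to $v_{j+1}$ and $\zeta_j$ twice. The choice $\rho=\kappa_{j+1}$ gives the next point $p_{j+1}$, and the choice $\rho=\kappa$ gives a point $p_{j+1}'$.

Since $\Phi$ is $1$-Lipschitz, both points lie within
\[
2C_0\sum_{i\ge0}\kappa_i+C_0\kappa\le5C_0\kappa=\gamma/2
\]
of $\Phi^{j+1}p\in\overline B_{1-2\gamma}$. In particular, all the densities $\zeta_j$ are supported in $B_1$, as the lemma requires. Adding up the errors, we obtain for $1\le j\le J$
\[
\langle v_j\rangle_{p_j',\kappa}\ge\langle v\rangle_{p,\kappa}-C\epsilon_0\sum_{i\ge1}i^{2(Q+s)}\theta^{i/8}\ge\langle v\rangle_{p,\kappa}-\gamma/2,
\]
provided $\epsilon_0$ is small.

We have $\cE^{-e}_{R_0}(1-v_j)=\cE^e_{R_0}(v_j)$. The same argument applied to $1-v$ and $-e$ therefore gives $q_j'$ within $\gamma/2$ of $\Phi^jq$, with $\langle v_j\rangle_{q'_j,\kappa}\le\langle v\rangle_{q,\kappa}+\gamma/2$. As $\Phi$ preserves $h_e$, the points $p_j',q_j'$ satisfy \eqref{eq:overhang} for $v_j$.
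\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

\begin{proof}
We identify elements of the Lie algebra with left-invariant vector fields. Let $\fk=e^\perp\oplus V_2\oplus\dots\oplus V_s$. Call a subalgebra $\fh$ \emph{admissible} if $e^\perp\subset\fh\subset\fk$ and $\fh$ is invariant under all $\Phi_{S_\lambda}$. Put
\[
\cM(\fh)=\{v\in\cL:\ X_ev\ge0,\ \ Yv=0\text{ for all }Y\in\fh\}.
\]
This set is compact and invariant under $v\mapsto v_{x,S_\lambda}$. We claim that for every admissible $\fh$,
\begin{equation}\label{eq:claim}
\sup_{j\ge0}\ \sup_{v\in\cM(\fh)}\theta^{j(\Gamma-\alpha)}\cN_j(v)<\infty\qquad\text{for all }\alpha<3 .
\end{equation}

\emph{Step 1: passing to a neighbourhood.} Suppose that \eqref{eq:claim} holds for $\fh$, and let $\alpha<3$. Then there are $n\ge1$ and an open set $\cU\supset\cM(\fh)$ in $\cL$ such that
\begin{equation}\label{eq:open}
\cN_n(v)\le\theta^{n(\alpha-\Gamma)}\qquad\text{for }v\in\cU .
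\end{equation}
Indeed, using \eqref{eq:claim} with an exponent in $(\alpha,3)$, we can choose $n$ so that this bound holds on $\cM(\fh)$. If $v_l\to v$ in $\cL$ and $x_l\in\Sigma_n(v_l)$ converge to $x$, then $x\in\Sigma_n(v)$, because having an overhang is a closed condition. Limits of $1$-separated families are $1$-separated. Thus $\cN_n$ is upper semicontinuous and integer-valued, and the set where the bound holds is open.

\emph{Step 2: the cubic gain.} Let $\fh$ be admissible. Let $Y\in\fh$ satisfy $\Phi_{S_\lambda}Y=\lambda^bY$ for all $\lambda$, where $b\ge1$, and put $Y'=[Y,X_e]$. Fix $R\ge1$. We show that if $v\in\cM(\fh)$, $0<\lambda\le1$, and $\mathcal X\subset\overline B_1$ is $1$-separated for $d_{S_\lambda}$, then
\begin{equation}\label{eq:rare}
\#\big\{x\in\mathcal X:\ |Y'v_{x,S_\lambda}|(B_R)>1/R\big\}\le C(Y,R)\,\lambda^{3-\Gamma}.
\end{equation}
Here $|\cdot|(B_R)$ denotes the total variation on the open ball.

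Averaging left translates of $v$ against a mollifier preserves $\cM(\fh)$, and total variation is lower semicontinuous. We may therefore assume that $v$ is smooth. Put $g=X_ev\ge0$. Since $Yv=0$, we have $Y^ig=((\operatorname{ad}Y)^iX_e)v$ for every $i$. In particular $Yg=Y'v$ and $Y^sg=0$. So $t\mapsto g(y\exp tY)$ is a nonnegative polynomial of degree less than $s$ for every $y$.

Right translations preserve Haar measure. Proposition \ref{prop:poly} therefore gives, for radii $R',R''$ depending on $Y$ and $R$,
\begin{equation}\label{eq:cubic}
\int_{B_{R+1}}(\sigma|Yg|-g)_+\le\int_{B_{R'}}\int_0^1(\sigma|Yg|-g)_+(y\exp tY)\,dt\,dy\le C\sigma^3\int_{B_{R''}}g\le C\sigma^3 .
\end{equation}
The last inequality follows by testing $X_ev\ge0$ against a cutoff, since $0\le v\le1$.

Let $W_x=B_{S_\lambda}(x,R)$. The same cutoff argument applied to $v_{x,S_\lambda}$ gives $\int_{W_x}g\le K\lambda^\Gamma$, with $K=K(R)$. If $x$ is counted in \eqref{eq:rare}, then, because $\Phi_{S_\lambda}Y'=\lambda^bY'$,
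\[
\lambda\int_{W_x}|Yg|\ge\lambda^b\int_{W_x}|Yg|>\lambda^\Gamma/R .
\]
For $\sigma=2KR\lambda$ it follows that $\int_{W_x}(\sigma|Yg|-g)_+\ge K\lambda^\Gamma$. The sets $W_x$, $x\in\mathcal X$, lie in $B_{R+1}$, and their overlap is bounded in terms of $R$. Summing over $x$ and using \eqref{eq:cubic} proves \eqref{eq:rare}.

\emph{Step 3: proof of \eqref{eq:claim}.} We use downward induction on $\dim\fh$. If $\fh=\fk$, then every $v\in\cM(\fh)$ is a nondecreasing function of $h_e$, and $\Sigma_j(v)$ is empty.

Let $\fh\ne\fk$. Then $[\fh,X_e]\not\subset\fh$, since otherwise $\fh\oplus\R X_e$ would be a proper subalgebra containing $V_1$. The stretches act diagonally on $\fk$, with eigenvalues $\lambda^b$ for integers $b\ge1$, because every nonzero bracket of length at least two involves $e^\perp$. So there is $Y\in\fh$ as in Step 2 with $Y'\notin\fh$. The subalgebra $\fh'$ generated by $\fh$ and $Y'$ is admissible, and \eqref{eq:claim} holds for it by induction.

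Fix $\alpha<3$, and let $n$ and $\cU\supset\cM(\fh')$ be given by Step 1. The compact sets
\[
\{v\in\cM(\fh):\ |Y'v|(B_R)\le1/R\}
\]
decrease to $\cM(\fh')$ as $R\to\infty$. We fix $R$ so large that this set lies in $\cU$.

Let $v\in\cM(\fh)$ and $\lambda=\theta^j$, and take a $d_{S_\lambda}$-net $\mathcal X$ of $\Sigma_j(v)$. The balls $B_{S_\lambda}(x,1)$, $x\in\mathcal X$, cover $\Sigma_{j+n}(v)$. Moreover,
\[
\Sigma_{j+n}(v)\cap B_{S_\lambda}(x,1)\subset x\,\Phi_{S_\lambda}\big(\Sigma_n(v_{x,S_\lambda})\big).
\]
Hence $\cN_{j+n}(v)\le\sum_{x\in\mathcal X}\cN_n(v_{x,S_\lambda})$. For the points counted in \eqref{eq:rare} we use the trivial bound on $\cN_n$, and for the others we use \eqref{eq:open}. This yields
\[
\cN_{j+n}(v)\le\theta^{n(\alpha-\Gamma)}\cN_j(v)+C\theta^{j(3-\Gamma)},
\]
with $C$ independent of $v$ and $j$. Thus $\theta^{j(\Gamma-\alpha)}\cN_j(v)$ increases by at most $C'\theta^{j(3-\alpha)}$ when $j$ is replaced by $j+n$. These increments are summable, which proves \eqref{eq:claim}.

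\emph{Step 4: conclusion.} Let $\fh_0$ be the subalgebra generated by $e^\perp$, which is admissible. Apply Step 1 to $\fh_0$ with $\alpha=5/2$. The compact sets $\{v\in\cL:\cE_R^e(v)\le1/R\}$ decrease to $\cM(\fh_0)$, so they lie in $\cU$ for large $R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

\begin{proof}
Let $n$ and $R$ be as in Proposition \ref{prop:count}, and write $F=Du$. It suffices to prove
\begin{equation}\label{eq:discrete}
\sum_{k\in\mathbb Z}\theta^{-k}|Z_{\theta^k}|\lesssim|F|(\G).
\end{equation}
Indeed, applying this to $u\circ\delta_t$ gives $\sum_k(t\theta^k)^{-1}|Z_{t\theta^k}|\lesssim|F|(\G)$, and we then integrate against $dt/t$ over $(\theta,1)$.

\emph{Step 1: the differences of norms.} We use the adjacent dyadic systems of Hyt\"onen and Kairema \cite[Theorem 4.1]{HK}. There are finitely many systems $(\cD^t_k)_{k\in\mathbb Z}$, $t=1,\dots,T$, with the following properties.
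\begin{itemize}
\item Each $\cD_k^t$ is a countable partition of $\G$ into Borel cubes of diameter $\lesssim\theta^k$, and $\cD^t_{k+1}$ refines $\cD_k^t$.
\item For a fixed integer $\ell\ge0$, depending on $R$, every ball of radius $2R\theta^k$ lies in a cube of $\cD^t_{k-\ell}$ for some $t$.
\end{itemize}
For each cube $I$, choose a unit vector $e_I$ with $F(I)=|F(I)|e_I$.

For $f\in\R^m$ and a unit vector $e$, put $\df_e(f)=|f|-e\cdot f$. This is a nonnegative sublinear function of $f$, equal to $\frac12|f|\,\big|f/|f|-e\big|^2$ for $f\ne0$. Consequently
\begin{equation}\label{eq:def}
\begin{gathered}
\big|f-|f|e\big|^2=2|f|\df_e(f),\qquad \df_e(f)\le2\df_{e'}(f)+|f||e-e'|^2,\\
|f||e-e'|^2\le4\df_e(f)+4\df_{e'}(f).
\end{gathered}
\end{equation}

For $I\in\cD^t_{k'}$ with $k'\le k$, and any set $W\subset\G$, define
\[
\Delta_{k,I}(W)=\sum_{i\ge0}\theta^i\sum_{\substack{I'\in\cD^t_{k+i}\\ I'\subset I\cap W}}\df_{e_I}(F(I')).
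\]
For $j\ge0$, let $\Delta_{k,j}$ be the sum of $\Delta_{k,I}$ over all cubes $I$ of generations $k-j-\ell$ and $k-j-\ell-1$, in all systems. If the sets $W_1,W_2,\ldots\subset W$ have overlap at most $K$, then $\sum_l\Delta_{k,j}(W_l)\le K\Delta_{k,j}(W)$.

The norms $M^t_k=\sum_{I\in\cD_k^t}|F(I)|$ are nondecreasing in $k$ and at most $|F|(\G)$. By the choice of $e_I$,
\[
\sum_{I\in\cD^t_{k'}}\Delta_{k,I}(\G)=\sum_{i\ge0}\theta^i\,(M^t_{k+i}-M^t_{k'}).
\]
Telescoping in $k$ therefore gives
\begin{equation}\label{eq:telescope}
\sum_{k\in\mathbb Z}\Delta_{k,j}(\G)\lesssim(j+1)\,|F|(\G).
\end{equation}

Next, let $\xi:\G\to[0,1]$ be $\theta^{-k}$-Lipschitz, with $\{\xi>0\}\subset I$. We claim that
\begin{equation}\label{eq:test}
\df_{e_I}\Big(\int\xi\,dF\Big)\lesssim\Delta_{k,I}(\{\xi>0\}).
\end{equation}
To see this, let $\xi_i=\sum_{I'\in\cD^t_{k+i}}(\inf_{I'}\xi)1_{I'}$ and $\xi_{-1}=0$. The $\xi_i$ increase uniformly to $\xi$. The function $\xi_i-\xi_{i-1}$ is constant on each $I'\in\cD^t_{k+i}$, takes values in $[0,C\theta^i]$, and vanishes on $I'$ unless $I'\subset\{\xi>0\}$. Sublinearity of $\df_{e_I}$ now gives \eqref{eq:test}.

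\emph{Step 2: good levels.} Fix $k$ and put $a=\theta^k$. For $j\ge0$ and a unit vector $e$, let
\[
A_j^e=a\,S^e_{\theta^{-j}},\qquad \omega_j=a^Q\theta^{-j\Gamma},\qquad \epsilon_j=\epsilon\,\theta^{j/8}.
\]
Here $\omega_j$ is the Jacobian of $\Phi_{A_j^e}$. The number $\epsilon>0$ will be fixed in Step 3, and until then no constant depends on it. Since $\|A_j^e-A_j^{e'}\|\le a\theta^{-j}|e-e'|$, it follows from \eqref{eq:basic} that
\begin{equation}\label{eq:boxes}
B_{A_j^e}(x,R)\subset B_{A_j^{e'}}(x,2R)\subset B(x,2Ra\theta^{-j})\qquad\text{if }|e-e'|\le\theta^j .
\end{equation}

For each $x$ and $j$, choose a cube $I_j(x)$ of generation $k-j-\ell$ containing $B(x,2Ra\theta^{-j})$. Write $e_j=e_j(x)=e_{I_j(x)}$. We call the level $j$ \emph{good} for $x$ if
\begin{equation}\label{eq:good}
\Delta_{k,j}\big(B_{A_j^{e_j}}(x,2R)\big)\le\epsilon_j^2\,\theta^{2j}\,\omega_j/a .
\end{equation}
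A good level has two properties.
\begin{enumerate}
\item[(i)] If $|e-e_j|\le\tau\theta^j$ with $\epsilon_j\le\tau\le\frac12$, then $\cE^e_R(u_{x,A_j^e})\lesssim\tau$.
\item[(ii)] If $\epsilon$ is small and $u_{x,A_j^{e_j}}$ has an overhang in direction $e_j$, then $|e_{j+1}-e_j|\le C_1\epsilon_j\theta^j$, where $C_1=C_1(\G,\gamma)\ge1$.
\end{enumerate}

To prove (i), write $A=A_j^e$ and $v=u_{x,A}$. Given $\zeta\in\cT_R$, define $\xi$ by $\xi_{x,A}=\zeta$, and put $f=(a/\omega_j)\int\xi\,dF$. By \eqref{eq:basic},
\begin{equation}\label{eq:f}
-\int v\,X_w\zeta=a^{-1}Aw\cdot f .
\end{equation}
The function $\xi$ is $1/a$-Lipschitz. By \eqref{eq:boxes} it is supported in $B_{A_j^{e_j}}(x,2R)$, which lies in both $I_j(x)$ and $I_{j+1}(x)$. So \eqref{eq:test} and \eqref{eq:good} give
\begin{equation}\label{eq:both}
\df_{e_j}(f)+\df_{e_{j+1}}(f)\lesssim\epsilon_j^2\theta^{2j}.
\end{equation}
Taking $w=e$ in \eqref{eq:f} shows that $|e\cdot f|\le R^Q$. By \eqref{eq:def} and \eqref{eq:both},
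\[
|f|-e\cdot f=\df_e(f)\le C\epsilon_j^2\theta^{2j}+\tau^2\theta^{2j}|f| .
\]
As $\tau\le\frac12$, we get first $|f|\lesssim1$, and then $\big|f-|f|e\big|\lesssim\tau\theta^j$. Now let $|w|\le1$ and $w\cdot e\ge0$. The vector $z=a^{-1}Aw$ satisfies $z\cdot e\ge0$ and $|z|\le\theta^{-j}$. Hence
\[
\int vX_w\zeta=-z\cdot f\le-z\cdot(f-|f|e)\lesssim\tau ,
\]
which proves (i).

For (ii), note that there is $c=c(\G,\gamma)>0$ such that every $v\in\cL$ with an overhang satisfies $|\int vX_w\zeta|\ge c$ for some unit vector $w$ and some $\zeta\in\cT_2$. Otherwise a limit of counterexamples would be constant on $B_2$ and still have an overhang. Apply this to $v=u_{x,A_j^{e_j}}$. By (i), $\cE_R^{e_j}(v)\le c/2$ when $\epsilon$ is small, so $|\int vX_{e_j}\zeta|\ge c/2$. The corresponding vector $f$ then has $|f|\ge c/2$ by \eqref{eq:f}. Now (ii) follows from \eqref{eq:both} and the last inequality in \eqref{eq:def}.

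\emph{Step 3: a common direction.} We claim that $\epsilon=\epsilon(\G,\gamma)$ can be chosen so that the following holds. If $x\in Z_a$ and the levels $0,\dots,J-1$ are good for $x$, then, with $e=e_J(x)$,
\begin{equation}\label{eq:aligned}
\cE_R^e(u_{x,A_j^e})\le1/R\quad\text{and}\quad u_{x,A_j^e}\text{ has an overhang in direction }e,\qquad 0\le j<J.
\end{equation}

We first show by induction on $j<J$ that
\begin{equation}\label{eq:turn}
|e_{j+1}-e_j|\le C_1\epsilon_j\theta^j .
\end{equation}
Suppose this is known for all smaller indices. Summing gives $|e_j-e_i|\le2C_1\epsilon_i\theta^i$ for $i\le j$. By (i), with $\tau=2C_1\epsilon_i$,
\[
\cE^{e_j}_R\big(u_{x,A_i^{e_j}}\big)\le CC_1\epsilon\,\theta^{i/8}\qquad\text{for }i\le j .
\]
Fix $\epsilon$ so small that (ii) applies, that $2C_1\epsilon\le\frac12$, and that $CC_1\epsilon\le\min(\epsilon_0,1/R)$. The function $u_{x,A_0^{e_j}}=u(x\,\delta_a\,\cdot)$ has a strong overhang in every direction. By Proposition \ref{prop:persist}, $u_{x,A_j^{e_j}}$ has an overhang in direction $e_j$, and (ii) gives \eqref{eq:turn}.

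Summing \eqref{eq:turn} gives $|e_J-e_j|\le2C_1\epsilon_j\theta^j$ for all $j<J$. One more application of (i) and Proposition \ref{prop:persist}, now in direction $e_J$, proves \eqref{eq:aligned}.

An overhang of $u_{x,A_j^e}$ forces $\int u\gtrsim\omega_j$, and $\omega_j\to\infty$. Since $u$ is integrable, every $x\in Z_a$ has a first level $J(x)<\infty$ that is not good.

\emph{Step 4: counting.} Fix $J\ge0$ and a cube $I$ of generation $k-J-\ell$. Put
\[
Z=\{x\in Z_a:\ J(x)=J,\ I_J(x)=I\},\qquad e=e_I,\qquad N_j=N_{A_j^e}(Z).
\]
The balls $B_{A_J^e}(x,2R)$ centred on a $d_{A_J^e}$-net of $Z$ lie in $I$ and have bounded overlap. Each of them violates \eqref{eq:good}. Therefore
\begin{equation}\label{eq:top}
a^{Q-1}N_J\lesssim\theta^{-J/4}\,\theta^{J(\Gamma-2)}\,\Delta_{k,J}(I).
\end{equation}

Next let $n\le j<J$, let $x$ belong to a $d_{A_j^e}$-net of $Z$, and put $v=u_{x,A_j^e}$. Suppose that $y=x\,\Phi_{A_j^e}(y')$ lies in $Z$, with $y'\in B_1$. Then
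\[
v_{y',S_{\theta^i}}=u_{y,A^e_{j-i}}\qquad\text{for }0\le i\le n .
\]
So \eqref{eq:aligned} at $y$ shows that $y'\in\Sigma_n(v)$, while \eqref{eq:aligned} at $x$ shows that $\cE_R^e(v)\le1/R$. Proposition \ref{prop:count} now gives
\[
N_{j-n}\le\theta^{n(5/2-\Gamma)}N_j .
\]
Comparing volumes, we also have $N_{j-1}\lesssim N_j$ for every $j\ge1$. Descend from level $J$ to level $0$, using the latter bound at most $n$ times and the former for all other steps. We obtain $N_0\lesssim\theta^{J(5/2-\Gamma)}N_J$. Together with \eqref{eq:top}, this gives
\[
a^{Q-1}N_0\lesssim\theta^{J/4}\,\Delta_{k,J}(I).
\]

The set $Z$ is covered by $N_0$ balls of radius $a$. Summing over $I$ and $J$, we find
\[
a^{-1}|Z_a|\lesssim\sum_{J\ge0}\theta^{J/4}\,\Delta_{k,J}(\G).
\]
Finally, sum over $k$. By \eqref{eq:telescope} and the convergence of $\sum_J(J+1)\theta^{J/4}$, we obtain \eqref{eq:discrete}.
\end{proof}

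\subsection{Proof of Theorem \ref{thmA} and Corollary \ref{corB}}\label{sec:final}

Now let $\G$ be an arbitrary Carnot group. We use three known results.
\begin{enumerate}
\item[(K1)] If $\sup_l|D1_{E_l}|(B_1)<\infty$, then a subsequence of $1_{E_l}$ converges in $L^1(B_1)$ \cite{GN}.
\item[(K2)] Let $E$ have locally finite perimeter. For $|D1_E|$-almost every $x$ there are $M,r_0>0$ such that, for $r\le r_0$,
\[
|D1_E|(B(x,r))\le Mr^{Q-1},\qquad \min\{|B(x,r)\cap E|,\,|B(x,r)\setminus E|\}\ge r^Q/M .
\]
Moreover, every $L^1_{\rm loc}$ limit of $\delta_{1/r}(x^{-1}E)$ as $r\to0$ has constant normal $\nu_E(x)$ \cite{Am,FSSC2,AKL}.
\item[(K3)] Let $K$ be compact, and let $\nu$ be a continuous map from $K$ to the unit sphere of $V_1$. Suppose that $h_{\nu(x)}(x^{-1}y)=o(d(x,y))$ uniformly for $x,y\in K$. Then there is $f$, with $f$ and $Df$ continuous, such that $f=0$ and $Df=\nu$ on $K$. This is a case of the Whitney extension theorem in Carnot groups \cite{FSSC2,VP}.
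\end{enumerate}

Let $\mathbb F$ be the free Carnot group with the same first layer and step as $\G$, and denote its balls by $\tilde B_r$. The canonical homomorphism $\pi:\mathbb F\to\G$ commutes with dilations and preserves heights. The following standard facts are checked in the appendix.

\begin{lemma}\label{lem:lift}
With constants depending only on $\G$, every measurable $W\subset B_1$ satisfies
\[
|\pi^{-1}W\cap\tilde B_1|\lesssim|W|\lesssim|\pi^{-1}W\cap\tilde B_2|,
\]
and the left-hand side is positive if $|W|>0$. Also $\pi(\tilde B_r)=B_r$ and $|D(1_E\circ\pi)|(\tilde B_4)\lesssim|D1_E|(B_4)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmA}]
We first find $\gamma=\gamma(\G,\eta,M)$ such that
\begin{equation}\label{eq:nonflat}
\beta_E(0,1)>\eta,\ \ |D1_E|(B_1)\le M\quad\Longrightarrow\quad 1_E\circ\pi\text{ has a strong overhang in every direction.}
\end{equation}
Suppose that this fails for $\gamma_l\to0$, sets $E_l$ and directions $e_l$. Put $\kappa_l=\gamma_l/(10C_0)$. By (K1) we may assume that $E_l\to E_\infty$ in $L^1(B_1)$ and $e_l\to e$. Then $\beta_{E_\infty}(0,1)\ge\eta$.

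By Lemma \ref{lem:lift}, $\pi^{-1}E_\infty$ does not agree almost everywhere in $\tilde B_1$ with any half-space $\{h_e>c\}$. So there are compact sets of positive measure
\[
K^+\subset\tilde B_1\cap\pi^{-1}E_\infty,\qquad K^-\subset\tilde B_1\setminus\pi^{-1}E_\infty,\qquad\text{with}\quad\max_{K^+}h_e<\min_{K^-}h_e .
\]
The functions $p\mapsto\langle1_{E_l}\circ\pi\rangle_{p,\kappa_l}$ converge to $1_{E_\infty}\circ\pi$ in $L^1(K^+\cup K^-)$. For large $l$ there are therefore $p\in K^+$ and $q\in K^-$ at which the first average exceeds the second by at least $\frac12$. These points form a strong overhang in direction $e_l$, a contradiction.

Now let $E$ be as in the theorem. Choose $\chi\in C_c^\infty(\tilde B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $\tilde B_3$, and put $u=\chi\cdot(1_E\circ\pi)$. By Lemma \ref{lem:lift},
\[
|Du|(\mathbb F)\lesssim1+|D1_E|(B_4).
\]
For $r\le1$, let $W_r\subset B_1$ be the set whose measure appears in the theorem. Applying \eqref{eq:nonflat} to $\delta_{1/r}(x^{-1}E)$ for $x\in W_r$ shows that $\pi^{-1}W_r\cap\tilde B_2\subset Z_r$. Hence $|W_r|\lesssim|Z_r|$, and Proposition \ref{prop:key} on $\mathbb F$ completes the proof.
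\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Write $\mu=|D1_E|$. We first show that $\beta_E(x,r)\to0$ for $\mu$-almost every $x$. Fix $\eta,M,r_0>0$. Let $W$ be the set of $x\in B_{1/2}$ such that $\mu(B(x,r))\le Mr^{Q-1}$ for $r\le r_0$ and $\limsup_{r\to0}\beta_E(x,r)>\eta$. By (K2) and translation, it suffices to show that $W$ is $\mu$-null.

Let $\sigma$ be the restriction of $\rho^{-2}\,dy\,d\rho$ to the set of $(y,\rho)\in B_1\times(0,1)$ with
\[
\beta_E(y,\rho)>3^{-Q}\eta,\qquad \mu(B(y,\rho))\le2^QM\rho^{Q-1}.
\]
By Theorem \ref{thmA}, $\sigma$ is finite. Let $x\in W$, and let $r$ be small with $\beta_E(x,r)>\eta$. For $(y,\rho)\in B(x,r)\times(2r,3r)$ we have $B(x,r)\subset B(y,\rho)\subset B(x,4r)$, so both conditions above hold. Hence
\[
\sigma\big(B(x,r)\times(2r,3r)\big)=r^{Q-1}/6 .
\]
Given a small $\tau>0$, the $5r$-covering lemma provides disjoint balls $B(x_i,r_i)$ of this kind, with $r_i<\tau$, such that the balls $B(x_i,5r_i)$ cover $W$. Then
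\[
\mu(W)\le M\sum_i(5r_i)^{Q-1}\le6\cdot5^{Q-1}M\,\sigma(\{\rho<3\tau\}),
\]
which tends to $0$ with $\tau$.

Next take a point $x$ at which $\beta_E(x,r)\to0$ and (K2) holds. By (K1), the sets $\delta_{1/r}(x^{-1}E)$ are precompact in $L^1_{\rm loc}$ as $r\to0$. Any limit $E_\infty$ has $\beta_{E_\infty}(0,\rho)=0$ for all $\rho$, so it agrees in each $B_\rho$ with some half-space $\{h_e>c\}$. The volume bounds in (K2) force $c=0$, and the constant normal forces $e=\nu_E(x)$. This proves the convergence.

For rectifiability we follow \cite{FSSC2}. By the theorems of Lusin and Egorov, $\mu$ is concentrated on countably many compact sets $K$ on which $\nu_E$ is continuous, (K2) holds with fixed $M$ and $r_0$, and
\[
r^{-Q}\big|\big(E\triangle x\{h_{\nu_E(x)}>0\}\big)\cap B(x,r)\big|\to0\qquad\text{uniformly for }x\in K .
\]
Let $x,y\in K$ and $r=d(x,y)>0$, and suppose that $|h_{\nu_E(x)}(x^{-1}y)|\ge\tau r$ with $0<\tau<1$. Then $B(y,\tau r)\subset B(x,2r)$ lies on one side of $x\{h_{\nu_E(x)}=0\}$. By (K2) at $y$, the symmetric difference above has measure at least $(\tau r)^Q/M$ in $B(x,2r)$. This is impossible once $r$ is small in terms of $\tau$. So (K3) applies, and $K$ lies in a $C^1_H$ hypersurface.
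\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{prop:poly}}

\begin{proof}
We may assume that $\int_0^1p=1$. By equivalence of norms on polynomials, $|p'|,|p''|\le K$ on $[-1,2]$, where $K=K(s)$. For $t\in[0,1]$, Taylor's formula gives
\[
0\le p\big(t-p'(t)/K\big)\le p(t)-\frac{p'(t)^2}{2K}.
\]
Let $W=\{t\in[0,1]:\sigma|p'(t)|>p(t)\}$. On $W$ we have $|p'|^2\le2Kp<2K\sigma|p'|$, so the integrand is at most $2K\sigma^2$. On $W$ we also have $p>0$ and
\[
\sigma^{-1}<|p'/p|\le\sum_i|t-z_i|^{-1},
\]
where the $z_i$ are the complex roots of $p$. Thus each point of $W$ is within $s\sigma$ of a root, and $|W|\le2s^2\sigma$. The integral is therefore at most $4Ks^2\sigma^3$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:lift}}

\begin{proof}
Horizontal curves project and lift under $\pi$ without change of length, so $\pi(\tilde B_r)=B_r$. Let $H=\ker\pi$. For a function $\zeta$ on $\mathbb F$, define
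\[
\zeta^\flat(\pi y)=\int_H\zeta(yz)\,dz=\int_H\zeta(zy)\,dz .
\]
The two integrals agree because conjugation acts unipotently on $H$. With a suitable normalisation of the Haar measure of $H$, we have $\int_{\mathbb F}\zeta=\int_\G\zeta^\flat$.

For $y\in\tilde B_r$, the set $\{z\in H:yz\in\tilde B_r\}$ is a neighbourhood of $0$ in $H$ and is contained in $\tilde B_{2r}$. So $(1_{\tilde B_r})^\flat$ is positive and bounded on $B_r$. For $y\in\tilde B_1$, the set $\{z\in H:yz\in\tilde B_2\}$ contains $H\cap\tilde B_1$. So $(1_{\tilde B_2})^\flat$ is bounded below on $B_1$. This proves the statements about $W$.

Finally, let $\zeta\in C_c^\infty(\tilde B_4)$ and $|w|\le1$. Then $\zeta^\flat\in C_c^\infty(B_4)$, and the second formula for $\zeta^\flat$ shows that $(X_w\zeta)^\flat=X_w\zeta^\flat$. Hence
\[
\Big|\int_{\mathbb F}(1_E\circ\pi)\,X_w\zeta\Big|=\Big|\int_\G1_E\,X_w\zeta^\flat\Big|\lesssim\|\zeta\|_\infty\,|D1_E|(B_4).\qedhere
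\]
\end{proof}

\end{document}
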